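\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\Z{\mathbb Z}
\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cD{\mathcal D}\def\cA{\mathcal A}
\def\g{\mathfrak g}\def\n{\mathfrak n}\def\fU{\mathfrak U}
\def\la{\lambda}\def\La{\Lambda}\def\eps{\epsilon}
\def\op{\operatorname}
\def\GL{\mathrm{GL}}\def\tr{\op{tr}}\def\Hom{\op{Hom}}\def\End{\op{End}}
\def\val{\op{val}}\def\wt{\op{wt}}\def\Res{\op{Res}}

\begin{document}
\title{Counting twisted Higgs bundles for ramified unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a closed formula for the number of semistable twisted unitary Higgs bundles attached to an arbitrary, possibly ramified, double cover of curves over a finite field of odd characteristic.
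\end{abstract}
\maketitle

\section{Introduction}
Fix a finite field $\F_q$ of odd characteristic $p$, a double cover $\nu:X'\to X$ of connected smooth projective curves over it, with involution $\sigma$, and a line bundle $L$ of degree $\ell$ on $X$. An $L$-twisted unitary Higgs bundle is a vector bundle $E$ on $X'$ with a Hermitian isomorphism $E\cong\sigma^*E^\vee$ and a skew-adjoint map $\phi:E\to E\otimes\nu^*L$. It is semistable if $(E,\phi)$ is. We count the points of the stack $\fU_n$ of semistable objects of rank $n$, for all $n$ and all covers, when $\deg\nu^*L>\deg\omega_{X'}$.

For the split cover $X\sqcup X$ the same data are ordinary twisted Higgs bundles. Mozgovoy and O'Gorman \cite{MO} counted these by a sum over partitions of products of zeta functions. The formula was conjectured in \cite{Mo}, following the wall-crossing approach of Chuang, Diaconescu and Pan \cite{CDP}, and its proof builds on \cite{Sch,MS,Me}. Chaudouard \cite{Ch} has since treated $\mathrm{SL}_n$.

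Unitary Higgs bundles for \'etale covers were used by Laumon and Ng\^o \cite{LN} and by Yun \cite{Yu} to prove fundamental lemmas. The closest enumerative work is that of Shu \cite{Sh1,Sh2}, who computed $E$-polynomials of generic $\GL_n\rtimes\langle\sigma\rangle$-character varieties and conjectured their mixed Hodge polynomials. A quotient of three series over partitions, with a condition on $2$-cores, already occurs there.

Our proof adds a framing vector and counts all objects, semistable or not. This sum converges $p$-adically, which allows a direct comparison with a count for $\GL_n$. The comparison is a function field counterpart of the singular Jacquet--Rallis transfer of Chaudouard and Zydor \cite{CZ}. To evaluate the resulting count, we extend the formula of \cite{MO} to arbitrary local conditions on the Higgs field (Corollary \ref{local}).

Degrees are taken over $\F_q$, and $g=1-\chi(\cO_X)$, $g'=1-\chi(\cO_{X'})$. If the branch divisor has degree $\rho$, then $g'-1=2g-2+\rho/2$. Let $\eta$ be the quadratic idele class character of the cover. Put $\eps=1$ if $\rho>0$, and $\eps=\eta(L\otimes\det\nu_*\cO_{X'})$ if $\rho=0$. Put $Z_h=Z_X$ for even $h$ and $Z_h=Z_{X'}/Z_X$ for odd $h$, where $Z_X$ is the zeta function. Let $a,l,h$ be the arm, leg and hook lengths of a box $s$. For $\iota=0,1$ define
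\begin{align*}
\cH_\iota(T,t)&=\sum_\la(q^{\ell+1-g}T)^{|\la|}M_{\iota,\la}^{\,\rho}
\prod_{s\in\la}\eps^{a+l}(qt)^{(\ell+2-2g)a}\,t^{-\ell l}Z_h(q^at^h),\\
\cH'(T,t)&=\sum_\la(q^{2\ell+1-g'}T)^{|\la|}
\prod_{s\in\la}(qt)^{(2\ell+2-2g')a}\,t^{-2\ell l}Z_{X'}(q^at^h).
\end{align*}
Here $M_{\iota,\la}$ is the monomial \eqref{M} if the $2$-core of $\la$ has at most $\iota$ boxes, and is zero otherwise. We set $0^0=1$. Points of stacks are counted with the weights $1/\#\op{Aut}$.

\begin{theorem}\label{main}
Assume that $\ell>g'-1$. Then the quotient below is regular at $t=1$ coefficientwise in $T$, and
\[
\sum_{n\ge0}(\eps q^{-\ell})^{\binom n2}\#\fU_n(\F_q)\,T^n
=\exp\Big(\frac12\sum_\zeta\Res_{t=\zeta}\log\cH'(\eps T^2,t)\frac{dt}t\Big)
\cdot\frac{\cH_0(T,t)\,\cH_1(T,t)}{\cH'(\eps T^2,t)}\bigg|_{t=1},
\]
where $\zeta$ runs over the roots of unity.
\end{theorem}

For the constant field extension, the answer is given by the polynomials of \cite{MO} at $t=\pm1$ (see \S\ref{alt}). We do not treat characteristic two or the boundary case $\ell=g'-1$.

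\section{Preliminaries}
\subsection{Partitions}
The boxes of $\la$ are the pairs $s=(i,j)$ with $i\ge0$ and $0\le j<\la_{i+1}$. We have $n(\la)=\sum i=\sum l$ and $n(\la')=\sum j=\sum a$. The content of $s$ is $j-i$. For $k\ge0$ put
\[\deg_k s=kj-(k+1)i.\]
If $k\ge|\la|$, these degrees are distinct, and they order the boxes by content and then by $-i$. For such $k$, let $\cA$ be the set of pairs $(s,s')$ with $0<\deg_ks'-\deg_ks\le k$. Thus $s'$ is either above $s$ on the same diagonal, or on the next diagonal and not above $s$.

Put $\theta_c=1$ if the last box of content $c$ has a right neighbour, and $\theta_c=0$ otherwise. A box with $b$ boxes below it on its diagonal is the first member of $\min(i,j)+b+\theta_{j-i}$ pairs in $\cA$ and the second member of $b+\min(i+1,j)$ pairs. Hence, for every filling $m:\la\to\Z$,
\begin{equation}\label{theta}
\sum_{j>i}m_s-\sum_{\cA}(m_{s'}-m_s)=\sum_s\theta_{j-i}m_s.
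\end{equation}
Gansner \cite{Ga} proved that the sum of $\prod_sx_{j-i}^{m_s}$ over reverse plane partitions $m\ge0$ of shape $\la$ equals $\prod_s(1-\prod_cx_c)^{-1}$, where $c$ runs over the contents in the hook of $s$. We take $x_c=q^{\theta_c}t$. Counting horizontal steps in the rim hook gives $\prod_cx_c=q^at^h$.

\subsection{Domino fillings}
Fix $\iota\in\{0,1\}$ and a filling $m$. A box is a \emph{source} if $m_s\equiv\iota\bmod2$, and a \emph{target} otherwise. A \emph{link} joins a source $s$ to its left or lower neighbour whenever that neighbour has entry $m_s+1$. Call $m$ \emph{ordered} if $m_{00}\ge0$, columns strictly increase, and rows weakly increase except across links. Then no box lies in two links, since the fourth box of the corresponding $2\times2$ square could not be filled.

An ordered filling is \emph{admissible} if its links cover all boxes, or if $\iota=1$, $m_{00}=0$ and they cover all boxes but the corner. Let $H$ be the number of horizontal links, put $\mu_s=m_s-2j$, and define
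\[
\wt(m)=q^{\mathrm v(m)-H/2}\,t^{\sum\mu_s/2},\qquad
\mathrm v(m)=\sum_{j>i}\Big\lfloor\frac{\mu_s}2\Big\rfloor-\sum_{\cA}\Big(\Big\lfloor\frac{\mu_{s'}-\mu_s}2\Big\rfloor+1\Big).
\]

\begin{lemma}\label{domino}
Admissible fillings exist exactly when the $2$-core of $\la$ has at most $\iota$ boxes. In that case a unique one, $m^0$, has least sum, and
$\sum_m\wt(m)=\wt(m^0)\prod_{h\text{ even}}(1-q^at^h)^{-1}$.
\end{lemma}
\begin{proof}
Give both boxes of a link the label $b_s$ equal to the entry of its source, and give an uncovered corner the label $-1$. This identifies admissible fillings with semistandard domino tableaux subject to the following bounds. For $\iota=0$, labels are even and $\ge0$. For $\iota=1$, they are odd and $\ge-1$, and $-1$ occurs only in the first row.

Let $I$ be the number of pairs in $\cA$ of the form (target, source). By \eqref{theta}, $\wt(m)$ is $q^{I-H/2}\prod_sx_{j-i}^{b_s/2}$ times a factor determined by the number of sources on each diagonal. All domino tilings of a simply connected region are related by flips of $2\times2$ squares \cite{Th}. A flip from vertical to horizontal exchanges a source and a target of consecutive degrees on one diagonal. It raises $I$ by one and $H$ by two. So $\wt(m)/\prod_sx_{j-i}^{b_s/2}$ is independent of $m$.

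Semistandard domino tableaux correspond to pairs of semistandard tableaux on the $2$-quotient of $\la$ \cite{SW,CL}. The dominoes with contents $c,c+1$ go, with their labels, to one diagonal of the tableau selected by the parity of $c$, and even hooks of $\la$ go to hooks of the quotient. Our bounds become a lower bound on the entries of each tableau: $(0,0)$ for $\iota=0$, and $(-1,1)$ for $\iota=1$. Subtract the least pair of tableaux, halve the entries, and apply Gansner's formula with the variables $x_cx_{c+1}$.
\end{proof}

We set
\begin{equation}\label{M}
M_{\iota,\la}=q^{(n(\la')-\lceil|\la|/2\rceil)/2}\,t^{(n(\la')-n(\la))/2}\wt(m^0).
\end{equation}
Thus $M_{1,(1)}=M_{0,(2)}=M_{0,(1,1)}=q^{-1/2}$, $M_{1,(2)}=q^{-3/2}t^{-1}$ and $M_{1,(1,1)}=q^{-1/2}t$. For $\mathbb P^1\to\mathbb P^1$ and $L=\cO$, Theorem \ref{main} gives $\#\fU_2(\F_q)=q^2/(q^2-1)$, which is the volume of $[\mathfrak{so}_2/\mathrm O_2]$.

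\subsection{$p$-adic volumes}
Let $F\subset F'$ be the function fields, $\A\supset\hat\cO$ the adeles and integral adeles of $F$, and $\psi$ a nontrivial character of $\A/F$. Write $|\beta|=q^{\deg\beta}$ for an idele $\beta$. For $\gamma\in\GL_n(\A)$, the lattice $\gamma\hat\cO^n$ defines a bundle $E_\gamma$ of degree $\deg\det\gamma$. Haar measures give volume one to integral points. Test functions are locally constant with compact support.

The \emph{linear model} of rank $n$ is $G=\GL_n$ acting on triples $(\phi,v,w)$ of an endomorphism, a vector and a covector. A \emph{unitary model} is $G=\mathrm U(V)$, for an $n$-dimensional Hermitian space $V$ over $F'$, acting on triples with $\phi$ self-adjoint and $w=(\,\cdot\,,v)$. For an adelic test function $f$ put
\[
J(f)=\int_{G(F)\backslash G(\A)}\sum_{(\phi,v,w)}f\big(\gamma^{-1}(\phi,v,w)\big)\chi(\det\gamma)\,d\gamma,
\]
the sum being over rational triples. Here $\chi\in\{1,\eta\}$ in the linear model, and $\chi=1$ otherwise. For a small compact open subgroup $\mathcal K$, this is a series indexed by $G(F)\backslash G(\A)/\mathcal K$. Fix a field isomorphism $\C\cong\C_p$.

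\begin{lemma}\label{padic}
The series $J(f)$ converges $p$-adically. It still converges when each term is split according to the Harder--Narasimhan type of the underlying Higgs bundle.
\end{lemma}
\begin{proof}
Fix a $\mathcal K$-stable adelic lattice. Each $\gamma$ then defines a bundle $E$ on $X$ or $X'$, and each bundle comes from finitely many double cosets. Take a large divisor $D$. Let $\Sigma_1$ be the group of those $\phi$ in the model that lie in $\Hom(E,E(-D))$, and $\Sigma_2$ the group of those $(v,w)$ that lie in $H^0((E\oplus E^\vee)(-D))$. The summand is invariant under translation by these finite $p$-groups. So the term has $p$-adic absolute value $O(\#\Gamma/\#\Sigma_1\#\Sigma_2)$, where $\Gamma=G(F)\cap\gamma\mathcal K\gamma^{-1}$.

Only finitely many bundles have slopes in a bounded interval, so $\#\Sigma_2\to\infty$. It remains to see that $\#\Gamma=O(\#\Sigma_1)$. Changing $D$ changes $\#\Sigma_1$ by a bounded factor, which settles the linear case. In the unitary case choose $\alpha\in F'$ with $\alpha/\bar\alpha$ nonconstant. The Cayley map $u\mapsto(u-1)(\bar\alpha u-\alpha)^{-1}$ embeds $\Gamma$ in the self-adjoint operators. Its values have bounded poles, since the characteristic polynomial of $u$ has constant coefficients.

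For the second assertion, keep those steps of the Harder--Narasimhan filtration of $E$ at which the slope drops by more than a large constant. Every contributing $\phi$ preserves them, and the type of $(E,\phi)$ depends only on the associated graded field. The elements of $\Sigma_1$ with zero graded part have bounded index, so they may replace $\Sigma_1$ above.
\end{proof}

Such series can be regrouped freely. In particular $J$ is independent of $\mathcal K$ and is $(G(\A),\chi)$-equivariant.

\section{Positive Higgs bundles}
In this section $G=\GL_n$ and $\g=\mathfrak{gl}_n$.

\subsection{Local integrals}
Let $K\supset\cO$ be a completion of $F$, with uniformizer $\varpi$. In local statements $q$ is the size of the residue field and $\psi$ has conductor $\cO$. At a place $x$ they are used with $t^{\deg x}$ in place of $t$. Put $d_t\gamma=\chi(\det\gamma)t^{-\val\det\gamma}d\gamma$.

For $|\la|=n$, index the basis of $K^n$ by the boxes of $\la$. Let $y_\la$ and $z_\la$ be the commuting shifts to the right and downwards, and let $v_\la=e_{00}$. Grade $V=K^n$ and $\g$ by $\deg_k$, and put $U=1+\g_{>0}$. Define
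\[
J_{\la,k}(f)=\int_{U\backslash G}\int_{\g_{\ge-k}\times V_{>0}}
f\big(\gamma^{-1}(z_\la+\alpha,v_\la+u)\big)\,\psi(\tr y_\la\alpha)\,d\alpha\,du\,d_t\gamma .
\]
The inner integral is $U$-invariant because $[y_\la,z_\la]=0$.

\begin{proposition}\label{hook}
The integrals $J_{\la,0}(f)$ and $J_{\la,n}(f)$ converge in $\C((t))$ to the same rational function $J_\la(f)$. For unramified $\chi$ and the indicator $\mathbf 1$ of the integral points,
\[J_\la(\mathbf1)=\prod_{s\in\la}\big(1-q^a(\chi(\varpi)t)^h\big)^{-1}.\]
\end{proposition}
\begin{proof}
Test functions are spanned by products of $\psi(-\tr y_0\phi)$ with the indicator of $(z_0+\La_1)\times(v_0+\La_2)$, for lattices $\La_i$. Attach to such a function the set
$\mathcal B=(y_0+\La_1^\perp)\times(z_0+\La_1)\times(v_0+\La_2)$.
By orthogonality of characters, the inner integral vanishes unless $\gamma\mathcal B$ meets
\[\mathcal Y_\la=(y_\la+\g_{>k})\times(z_\la+\g_{\ge-k})\times(v_\la+V_{>0}).\]
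For $|\mu|=n$, let $C_\mu(y,z,v)$ be the matrix with columns $y^jz^iv$, $(i,j)\in\mu$. Then $C_\la(\mathcal Y_\la)\subset U$, so only those $\gamma$ with $\gamma^{-1}\in C_\la(\mathcal B)U$ contribute. This proves convergence.

Let $f_\mu$ be the function with standard lattices and $(y_0,z_0,v_0)=\varpi^{-1}(y_\mu,z_\mu,v_\mu)$. It is invariant under $G_1=1+\varpi\g(\cO)$, and $C_\mu(\mathcal B)\subset G_1\tau$ with $\tau=\op{diag}(\varpi^{-1-i-j})$. So only $U\tau^{-1}G_1$ contributes to $J_{\mu,k}(f_\mu)$, and there the two additive characters cancel. As $\chi$ is tame,
\begin{equation}\label{diag}
J_{\mu,k}(f_\mu)=c_{\mu,k}\,\chi(\det\tau)\,t^{\val\det\tau},
\end{equation}
with $c_{\mu,k}>0$ independent of $\chi$. If $J_{\la,k}(f_\mu)\ne0$, then $C_\mu$ is invertible somewhere on $\mathcal Y_\la$, so some bijection $\mu\to\la$ does not decrease $\deg_k$. For $k=0$ this means that $\la$ dominates $\mu$. For $k=n$ it implies that contents do not decrease. In both cases, either $\la=\mu$ or $\la$ has larger total content. In particular the $J_{\la,0}$ are linearly independent.

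Consider the $\C((t))$-space of functionals which transform under $G$ like $J_{\la,k}$, and whose Fourier transform in $\phi$ is supported on pairs $(y,v)$ with $y$ nilpotent. It contains all $J_{\la,k}$. Each such pair has the form $V=\bigoplus K[y]/y^{a_i+b_i}$, $v=(y^{b_i})$, so there are finitely many orbits (cf.\ \cite{AH}). An orbit carries at most one functional up to a scalar, and none unless $\val\det$ vanishes on its stabilizer. The latter condition forbids $v$ to lie in a proper direct summand. If $a_i\ge a_j$ and $b_i\le b_j$ for some $i\neq j$, an automorphism removes the $j$-th component of $v$. So we need $a_1>\dots>a_r\ge1$ and $b_1>\dots>b_r\ge0$, that is, Frobenius coordinates of a partition of $n$. Therefore the $J_{\la,0}$ form a basis.

Conjugation by $\op{diag}(\varpi^{j-i})$ shows that $J_{\la,k}$ is an eigenvector for rescaling $\phi$, with eigenvalue in $q^\Z t^{n(\la')-n(\la)}$. Hence $J_{\la,n}$ is a combination of the $J_{\mu,0}$ with the same total content. Evaluation on the $f_\mu$ and \eqref{diag} give $J_{\la,n}=cJ_{\la,0}$, with $c>0$ independent of $\chi$. For $\chi=1$ both take a value in $1+t\C[[t]]$ on $\mathbf 1$, so $c=1$.

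For $k=n$ the group $U$ is maximal unipotent. By the Iwasawa decomposition, $J_\la(f)$ is a sum over the lattices $\bigoplus\varpi^{-m_s}\cO e_s$. The summand is an exponential in $m$ times a fixed test function evaluated at $\varpi^{m_{00}}$ and the $\varpi^{m_{s'}-m_s}$, for neighbouring boxes. Such a sum is rational. For $f=\mathbf1$ it runs over reverse plane partitions, and the ratio of volumes is $q$ raised to the power \eqref{theta}. Gansner's formula finishes the proof.
\end{proof}

\subsection{Factorization}
We return to adelic test functions. For a class $\mathcal T$ of bundles with a rational endomorphism, put
\[
A_{\mathcal T}(f)=\int_{G(F)\backslash G(\A)}\sum_{\phi:\,(E_\gamma,\phi)\in\mathcal T}f(\gamma^{-1}\phi\gamma)\,d_t\gamma .
\]
Define $B_{\mathcal T}(f)$ for functions of $(\phi,v)$ by also summing over $v\in F^n$. The subscripts $+,0,-$ denote the classes where all Harder--Narasimhan slopes of the pair are positive, zero or negative. In $B_-$ we use $w$ in place of $v$. Each coefficient of $t^d$ is then a finite sum.

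For functionals in ranks $r$ and $s$, let $(\Phi*\Psi)(f)$ be the value of $\Phi\otimes\Psi$ on the constant term of $f$. To form the constant term, average $f$ over $G(\hat\cO)$ against $\chi\circ\det$, restrict to block upper triangular $\phi$, and integrate over the corner block $\n(\A)$. The vector $v$ lies in the first block and $w$ in the last. This product is associative, and we extend it to sums over all ranks. For a rational block diagonal $\phi=\phi_1\oplus\phi_2$, Poisson summation gives
\begin{equation}\label{step}
\int_{\n(F)\backslash\n(\A)}\sum_{\alpha\in\n(F)}f(\phi+\alpha+[\phi,u])\,du
=\sum_{z}\int_{\n(\A)}f(\phi+\alpha)\psi(-\tr z\alpha)\,d\alpha,
\end{equation}
where $z:F^r\to F^s$ satisfies $z\phi_1=\phi_2z$.

A \emph{chain} $Q$ is a sequence of nonconstant monic polynomials $Q_i\in F[y]$ with $Q_{i+1}\mid Q_i$. On $F^n=\bigoplus F[y]/Q_i$, let $y_Q$ be multiplication by $y$, let $z_Q$ project each summand to the next, and let $v_Q$ be the unit of the first. Let $U_Q=1+\mathfrak u_Q$ be the block upper unitriangular group. Put
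\[
P(f)=\sum_Q\int_{U_Q(\A)\backslash G(\A)}\int_{\mathfrak u_Q(\A)}f\big(\gamma^{-1}(y_Q+\alpha,v_Q)\big)\psi(-\tr z_Q\alpha)\,d\alpha\,d_t\gamma .
\]
Define $P^\vee$ on functions of $(\phi,w)$ by transposing and replacing $t$ by $t^{-1}$. For a square idele $\xi$ of degree $c$, put $f_\xi(\phi,v,w)=f(\phi,\xi v,\xi w)$. Then $P(f_\xi)=t^{cn}P(f)$.

\begin{lemma}\label{chain}
Let $\mathcal T$ be the class $+$, or the class of pairs whose underlying bundle has positive slopes. Then $B_{\mathcal T}(f_\xi)=(P*A_{\mathcal T})(f_\xi)$ for $c\gg0$.
\end{lemma}
\begin{proof}
Both classes are closed under extensions and torsion-free quotients. So if a saturated subobject lies in $\mathcal T$, membership in $\mathcal T$ depends only on the quotient.

The terms with $v=0$ give $A_{\mathcal T}$. A nonzero $v$ generates a submodule $F[y]/Q_1$. Unfold the integral to its stabilizer and apply \eqref{step}. The terms with $z=0$ give the chains of length one, multiplied by $A_{\mathcal T}$. A nonzero $z$ has image $F[y]/Q_2$ with $Q_2\mid Q_1$. Repeat the step in the quotient, with $z(1)$ in place of $v$. The new unipotent group fixes $z$, so it preserves the integral already formed. The process stops after at most $n$ steps.

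At each step a nonzero integrand forces $\xi v$, $\phi$ and $z$ to induce maps of the graded bundles with poles bounded in terms of $f$. So the new subquotient is generically generated by line bundles of degree $\ge c-O(1)$, and it lies in $\mathcal T$, as the unfolding requires. The same bounds show that all sums are finite in each degree.
\end{proof}

Call $f$ \emph{ample} if it is invariant under translations of $\phi$ by $\beta\g(\hat\cO)$ for some idele with $\deg\beta>2g-2$. Let $\hat f$ be the Fourier transform in $\phi$, for the self-dual measure. If $f$ is ample and $\hat f(\gamma^{-1}y\gamma,\cdot)\ne0$ with $y$ rational, then $y$ maps $E_\gamma$ to a twist of $E_\gamma$ of negative degree. Hence $y$ is nilpotent.

Apply Lemma \ref{chain} to the second class. Poisson summation gives $B_{\mathcal T}(f_\xi)=B_{\mathcal T}(\hat f_\xi)$. Comparing the coefficients of $t^{cn}$ as $c$ varies, we get $P(f)=P(\hat f)$. For ample $f$ only the chains $Q_i=y^{\la_i}$ contribute to $P(\hat f)$. By Fourier inversion, each gives $q^{(1-g)\sum\la_i^2}$ times the adelic version of $J_{\la,0}(f)$.

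Suppose now that $f=\prod_xf_x(\beta_x^{-1}\phi,v)$ is ample, with $\deg\beta=d$. Choose an idele $\mathfrak d$ such that $\psi(\mathfrak d^{-1}\cdot)$ has conductor $\hat\cO$, and use this character locally. Conjugating by $\op{diag}((\mathfrak d\beta)^j\beta^{-i})$, we obtain
\begin{equation}\label{euler}
P(f)=q^{(1-g)n+d\binom{n+1}2}\sum_{|\la|=n}
\big(\chi(\mathfrak d\beta)(qt)^{d+2-2g}\big)^{n(\la')}\big(\chi(\beta)t^{-d}\big)^{n(\la)}\prod_xJ_\la(f_x).
\end{equation}
This is a rational function by Proposition \ref{hook}.

\begin{theorem}\label{linear}
On ample functions the following hold.
\begin{enumerate}
\item $A_+$ is rational with poles only at roots of unity, and $A_+*A_0*A_-=1$.
\item For $c\gg0$, the rational function $B_+(f_\xi)$ has no poles with $|t|_p=1$.
\item For $c\gg0$, the function $(B_+*A_0*B_-)(f_\xi)=(P*P^\vee)(f_\xi)$ has value $J(f_\xi)$ at $t=1$.
\end{enumerate}
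\end{theorem}
\begin{proof}
For ample $f$, a contributing $z$ in \eqref{step} is a morphism from the subobject to a negative twist of the quotient. It vanishes at any step of a Harder--Narasimhan filtration. Constant terms of ample functions are ample, so these filtrations factor our counts under $*$.

Twisting by a square idele of degree $d>0$ multiplies the rank $r$ part by $t^{dr}$. Call this operator $S$, and let $C$ count the pairs with slopes in $(0,d]$. Then $A_+=S(A_+)*C$ and $S(A_0*A_-)=C*A_0*A_-$. Induction on the rank gives rationality and locates the poles. It also follows that $A_+*A_0*A_-$ is fixed by $S$, so it vanishes in positive rank.

The series in (2) is a subseries of the one in Lemma \ref{padic}, for a test function that forces $w=0$ on positive objects. It therefore converges for $|t|_p=1$. In (3), for large $c$, the vector $v$ lies in the positive part of the filtration and $w$ factors through the negative part. Sum by Harder--Narasimhan type, then use Lemma \ref{chain}, its transpose, and (1).
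\end{proof}

\begin{corollary}\label{local}
On ample functions, $A_+$ is the unique series with rank zero term $1$ such that $P*A_+$ is regular at all roots of unity, and whose other terms are rational, vanish at $t=0$, and have no poles on $\mathbb P^1$ except at roots of unity.
\end{corollary}
\begin{proof}
When $\zeta^c=1$, the polar part of $(P*A_+)(f_\xi)$ at $\zeta$ is polynomial in $c$. It vanishes for large $c$, hence for $c=0$. Regularity at infinity follows from (1). Uniqueness follows by induction on the rank.
\end{proof}

Thus \eqref{euler} determines the number of semistable $L$-twisted Higgs bundles of every rank and degree, weighted by any class function of $\phi|_D$, as long as $\ell>2g-2+\deg D$. Without local conditions, $*$ becomes the ordinary product if rank $r$ is given the weight $q^{-\ell\binom r2}T^r$. Then $\log A_+$ equals $0$ at $t=0$ and $-\log A_0$ at $t=\infty$, so
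\begin{equation}\label{res}
\log A_0=\sum_\zeta\Res_{t=\zeta}\log P\,\frac{dt}t .
\end{equation}
This is the degree zero formula of \cite{MO} in residue form.

\section{Main result}
\subsection{Singular transfer}
Take $\chi=\eta$ in the linear model. Fix a place $o$ that splits in $F'$. Over $K=F_o$ every model becomes the linear one. Call a triple \emph{regular} if both $v$ and $w$ are cyclic for $\phi$.

\begin{theorem}\label{transfer}
Let $\cD(f_o)=\sum_iJ(f_i^o\otimes f_o)$ be a finite sum over models of rank $n$, with fixed test functions $f_i^o$ away from $o$. If $\cD$ vanishes on the regular locus, then $\cD=0$.
\end{theorem}

The use of the Weil representation below follows \cite{BP,Zh}, and the shears come from \cite{AGRS}. The group $\mathrm{SL}_2(K)$ acts on functions of $(v,w)$; after a Fourier transform in $w$, this is its linear action on $V\oplus V$. Upper unipotent elements multiply by $\psi(s\,wv)$, diagonal elements dilate, and the Weyl element is the Fourier transform. A \emph{shear} is a map $(\phi,v,w)\mapsto(\phi+s\,v\otimes w,v,w)$ with $s\ne0$.

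\begin{lemma}\label{vanish}
Let $n\ge1$. A distribution $\cD$ supported over one characteristic polynomial, and invariant under $G=\GL_n(K)$, under $\mathrm{SL}_2(K)$ and under one shear, is zero.
\end{lemma}
\begin{proof}
Suppose not. Among the finitely many conjugacy classes occurring in the support, choose one of largest dimension, say that of $\phi$. Let $\mathcal C$ be the commutant of $\phi$. By Frobenius reciprocity, over this class $\cD$ corresponds to a nonzero distribution $\delta$ on $V\times V^*$, invariant under $\mathcal C^\times$ and $\mathrm{SL}_2(K)$.

For $(v,w)$ in its support, dilations and the shear put infinitely many points of the line $\phi+Kv\otimes w$ in the class of $\phi$. So $v\otimes w\in[\g,\phi]$, that is, $w\mathcal Cv=0$. Hence $\delta$ is supported on the spaces $W\times W^\perp$, with $W$ a $\mathcal C$-submodule.

Such a $W$ is a sum of submodules of the primary cyclic summands of $V$, so there are finitely many. Stability under the injections and surjections between summands shows that the lengths of these submodules and of their quotients are similarly ordered. Consequently
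\begin{equation}\label{dim}
\dim\mathcal C=\dim\End_\phi W+\dim\End_\phi(V/W).
\end{equation}

Let $\La_1,\dots,\La_r$ be a minimal family of these spaces covering the support. Each is its own annihilator. For $(u_i)\in\prod_{i\ge2}\La_i$ in a nonempty open set, the distribution $\prod_{i\ge2}(\psi\langle u_i,\cdot\rangle-1)\,\delta$ is nonzero and supported on $\La_1$. We may arrange that the subset sums of the $u_i$ are distinct modulo $\La_1$. The Fourier transform of this distribution is $\La_1$-invariant, and it is a signed sum of the translates of $\delta$ by these subset sums. It follows that, along a dense Zariski open subset of $\La_1=W\times W^\perp$, the distribution $\delta$ is a nonzero multiple of Haar measure.

Let $\mathsf P$ be the stabilizer of $W$, with nilradical $\n$, and let $\mathcal Y=\mathsf P\phi+\n$. By \eqref{dim}, $\mathsf P\phi$ is Zariski open in $\mathcal Y$. Give $\mathcal Y$ the product $d\phi'$ of the invariant measure on the Levi orbit and Haar measure on $\n$. Its average over $G(\cO)$ is the invariant measure on $G\phi$. Thus an open part of the support of $\cD$ is a dense open subset of $G\times^{\mathsf P}(\mathcal Y\times\La_1)$. On it, $\cD$ is a multiple of the $G(\cO)$-average of
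\[\varrho(\phi')\,d\phi'\,dv\,dw,\qquad\varrho(\gamma\phi)=|\det\gamma_W|^{-1}|\det\gamma_{V/W}|\quad(\gamma\in\mathsf P).\]
The shear preserves $d\phi'\,dv\,dw$. So $\varrho$ agrees at any two points of $\mathsf P\phi$ that differ by a rank one element of $\n$. Two generic points of $\phi+\n$ are joined within $\mathsf P\phi$ by changing one matrix entry at a time. Hence $\varrho$ is constant on $\mathsf P\phi\cap(\phi+\n)$. But the element acting by $\varpi$ on $W$ and by $\varpi^{-1}$ on a complement preserves this set and multiplies $\varrho$ by $|\varpi|^{-n}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
We use induction on $n$, the case $n=0$ being trivial. The distribution $\cD$ is $G(K)$-invariant. On its support, the coefficients of the characteristic polynomial and the invariants $b_i=w\phi^iv$ lie in $F$ and are bounded away from $o$. So each of them takes a discrete set of values.

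Fix values of $b_0\ne0$ and $b_1$. By Witt's theorem, the rational solutions of $wv=b_0$ in a model, if there are any, form one $G(F)$-orbit, and the adelic ones form one $G(\A)$-orbit. Fix a solution, with stabilizer $G'$. With respect to $\langle v\rangle\oplus\ker w$, one block of $\phi$ is fixed by $b_1$. The other three form a model of rank $n-1$ for $G'$, with the same regular locus.

Unfolding turns this part of $J(f)$ into the functional $J$ for $G'$, applied to $\int\alpha(\gamma)f(\gamma^{-1}\cdot)\chi(\det\gamma)\,d\gamma$. Here $\alpha=\alpha^o\alpha_o$ is a test function whose integral over each relevant coset $G'(\A)\gamma$ is one. This only regroups a series that converges by Lemma \ref{padic}. So, under Frobenius reciprocity, this part of $\cD$ corresponds to a distribution of the same kind in rank $n-1$, and it vanishes. Thus $\cD$ is supported on $b_0=0$, and it is invariant under the upper unipotent subgroup of $\mathrm{SL}_2(K)$.

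Choose $s\in F^\times$ very small away from $o$. Consider the shear with parameter $s$, and the conjugate of multiplication by $\psi(sb_0)$ by the Fourier transform in $(v,w)$. Both commute with $G(\A)$, preserve sums over rational triples, and fix all $f_i^o$. So $\cD$ is invariant under a shear and under a nontrivial lower unipotent element, hence under $\mathrm{SL}_2(K)$. Dilations and discreteness now force all $b_i$ to vanish on the support. There the shear preserves the characteristic polynomial, and Lemma \ref{vanish} applies to each of its values.
\end{proof}

\subsection{Branch points}
We use the Jacquet--Rallis fundamental lemma in the following form.

\begin{lemma}\label{FL}
Let $\mathbf k$ be a finite field, $S=\mathbf k[[s_1,s_2]]/(f_1,f_2)$ a finite ring, and $\mathbf k'$ a quadratic \'etale $\mathbf k$-algebra. The number of ideals $I\subset S\otimes\mathbf k'$ with $\op{Ann}I=\sigma I$ is $\sum_{I\subset S}(\pm1)^{\dim I}$, with the sign $+$ exactly when $\mathbf k'$ is split.
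\end{lemma}
\begin{proof}
The split case is clear. Otherwise, Weierstrass preparation gives $S=R/f$ with $R=\cO[y]/Q$, $Q$ monic and $\cO=\mathbf k[[s_1]]$. Only a finite quotient of $\cO$ matters, so we may replace $\cO$ by the integers of a highly ramified $p$-adic field. Take $\phi=y$, $v=1$, and let $w$ be $f$ times a generator of $\Hom_\cO(R,\cO)$. The two sides then count lattices between $R$ and $f^{-1}R$. They are the unitary and linear orbital integrals of the integral points (cf.\ \cite[\S2]{Yu}), which are equal by \cite[Theorem 1]{BP}.
\end{proof}

Let $x$ be a branch point, with residue field $\mathbf k$. Write $K'=K(\pi)$ with $\pi^2=\varpi$, so that $\eta_x(-\varpi)=1$. A \emph{trivial sign} is a power of $\eta_x(-1)$ with exponent independent of $x$. Its product over the branch points is one.

A $\sigma$-stable lattice $\La\subset K'^n$ is the sum of its even and odd parts. Put $Z=\phi/\pi$ and $N=\lfloor n/2\rfloor$. Suppose that $Z\La\subset\La$, that $v\in\La$, and that $\La$ has a basis
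\[\mathbf b=(b_1,Zb_1,\dots,b_N,Zb_N)\quad\text{or}\quad\mathbf b=(v,b_1,Zb_1,\dots,b_N,Zb_N)\]
with all $b_i$ of parity $\iota$, the second form being allowed only for $\iota=1$. Then set
\[\omega_\iota(\La;\phi,v)=\eta_x(\pi^N\det\mathbf b).\]
Otherwise set $\omega_\iota=0$. Let $\Delta$ be the block of $Z\bmod\pi$ with source of parity $\iota$, with the column $v$ adjoined when $n$ is odd. For fixed $\La$, the weight $\omega_\iota$ is a constant multiple of the Legendre symbol $\eta(\det\Delta)$. Finally, write $\det(y-Z)\equiv y^{n-2N}Q_Z(y^2)\bmod\pi$.

\begin{lemma}\label{match}
Let $(\phi,v,w)$ be regular, with $(\phi^jv)$ the standard basis. Assume that $Z$ is integral over $\cO$ and that $Q_Z(0)\ne0$. Give $K'^n$ the Hermitian form with Gram matrix $(w\phi^{i+j}v)$, of determinant $\op{disc}$. Then, up to a trivial sign,
\[\sum_{\La:\,w\in\La^*}\omega_1(\La;\phi,v)=\eta_x(\op{disc})^{n+1}\,\#\{\text{self-dual $Z$-stable lattices containing }v\}.\]
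\end{lemma}
\begin{proof}
Let $R=\cO[\pi,Z]$. For odd $n$, Hensel's lemma splits off a summand of rank one. On it each side admits exactly one lattice if $wv$ is integral there, and none otherwise. On the rest $Z$ is invertible, so $\sigma$ acts freely on the spectrum. The lattices lie between $Rv$ and its dual, and we can apply Lemma \ref{FL} at each point $u=Z^2$ once we know the weights.

Let $\La_1\subset\La_2$ be a minimal step, supported at a point $u$ of degree $d$. Choose the $b_i$ for $\La_2$ so that $b_i\in\La_1$ for $i>d$. Then $\phi b_1,\dots,\phi b_d,b_{d+1},\dots,b_N$ serve for $\La_1$. This multiplies $\det\mathbf b$ by $(-\varpi)^d\op{Nm}u$, up to $1+\varpi\cO$. So the weight changes sign exactly when $u$ is inert.

The smallest lattice $Rv$ has the basis $(v,\dots,Z^{n-1}v)$ for odd $n$ and $(Zv,\dots,Z^nv)$ for even $n$. Up to a trivial sign its weight is $1$ or $\eta_x(\det Z)$, respectively. If $n$ is even and a self-dual $Z$-stable lattice exists, then $\eta_x(\det Z)=\eta_x(\op{disc})$, because a skew-symmetric matrix over $\mathbf k$ has square determinant.
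\end{proof}

The next lemma removes the restriction $Q_Z(0)\ne0$.

\begin{lemma}\label{springer}
There is a function $\varphi$ on monic polynomials of degree $N$ over $\mathbf k$, vanishing when $Q(0)=0$, such that inserting the factor $\varphi(Q_Z)$ does not change the sums
\[\sum_{Z\in\mathfrak{so}_n(\mathbf k)}\psi(\tr YZ),\qquad\sum_{Z\text{ odd}}\eta(\det\Delta)\,\psi(\tr YZ).\]
Here $\psi$ is a nontrivial character of $\mathbf k$, the operator $Y$ is nilpotent and lies in the same space as $Z$, and the quadratic form and $v$ are arbitrary.
\end{lemma}
\begin{proof}
In the monoid algebra of monic polynomials, let $\mathcal R$ be the subalgebra generated by
\[e_k^\pm=\sum_{u\in\F_{q^k}}\big(1\pm\eta(\op{Nm}u)\big)[\op{char}u].\]
Each $\F_{q^k}$ has a nonzero square and a nonsquare of degree $k$. So the $e_k^\pm$ remain algebraically independent when the polynomials vanishing at $0$ are set to zero. Hence the linear form ``sum of coefficients'' on the degree $N$ part of $\mathcal R$ is given by some $\varphi$ with the required support. It suffices to show that both sums, with $[Q_Z]$ inserted, lie in $\mathcal R$.

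For the first sum we use Lusztig induction $R_{\mathfrak t}$ from the Lie algebras of maximal tori, defined by Frobenius traces on the Grothendieck--Springer resolution. It has the following properties \cite{Le}. A function of the characteristic polynomial is the Weyl group average of the inductions of its restrictions to the $\mathfrak t_w$. Induction commutes with the Fourier transform up to a scalar. On nilpotent elements, $R_{\mathfrak t}(f)$ depends only on $f(0)$. So the first sum is a combination of the elements $\sum_{Z\in\mathfrak t_w(\mathbf k)}[Q_Z]$, which are monomials in the $e_k^\pm$.

Call the second sum $S(Y)$. For odd $n$, summing over $Zv$ forces $Y$ to map the odd part into the hyperplane $Z(\text{odd part})$. Grouping by this hyperplane reduces us to even $n$. If $Y$ has a graded Jordan block of odd size, rescaling that block by a nonsquare shows that $S(Y)=0$.

For nilpotent $Y',Y''$ on spaces with equal even and odd dimensions, orthogonality of characters shows that the sum of $S$ over all block triangular extensions is $S(Y')S(Y'')$ times a power of $q$. Nonsplit extensions have larger orbits than $Y'\oplus Y''$. So, by induction on $n$ and descending induction on the orbit, we may assume that one of the two blocks of $Y$ is invertible. Such a $Y$ amounts to a nilpotent $N\times N$ matrix, and a normalization of $S$ is then a homomorphism on the classical Hall algebra. That algebra is generated by the zero matrices \cite[Ch.~II]{Mac}. For these, $S$ is a multiple of $\sum_U[\op{char}U]$ or of $\sum_U\eta(\det U)[\op{char}U]$, over $U\in\mathfrak{gl}_N(\mathbf k)$. Primary decomposition gives
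\[\sum_N\frac{\sum_U[\op{char}U]}{\#\GL_N(\mathbf k)}=\exp\sum_k\frac{e_k^++e_k^-}{2k(q^k-1)},\]
and likewise for the twisted sum, with $e_k^+-e_k^-$.
\end{proof}

To obtain a test function from $\omega_\iota$, fix a lattice $\La_0$ with $N$ odd basis vectors whose part of parity $\iota$ is $\pi^\iota\cO^n$. Divide $\omega_\iota(\La_0;\cdot)$ by the volume of the stabilizer of $\La_0$. The result is invariant under translations of $\phi$ by $\varpi\g(\cO)$, and integration over $G$ becomes summation over lattices. Put $\deg\La=\frac12\op{length}(\La/\cO[\pi]^n)$, using relative length. We write $J_\la(\omega_\iota)$ for the value of $J_\la$ on this function times $t^{\deg\La_0}$.

\begin{lemma}\label{ram}
Let $\kappa=q^{-1/2}\sum_{u\in\mathbf k}\eta(u)\psi(u/\varpi)$. Up to a trivial sign,
\[J_\la(\omega_\iota)=\kappa^{n(\la')}q^{\lfloor n^2/4\rfloor-\binom{n+1}2}\sum_{m\text{ admissible}}\wt(m).\]
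\end{lemma}
\begin{proof}
We compute $J_{\la,n}$. The $U$-orbits of lattices are represented by $\bigoplus\pi^{-\mu_s}\cO[\pi]e_s$. Put $m_s=\mu_s+2j$. Integrality of $v_\la$ and $z_\la/\pi$ gives $m_{00}\ge0$ and strictly increasing columns. At a descent along a row, the character is nontrivial on the corresponding matrix entry, and the integral vanishes unless the descent is a link. So $m$ is ordered.

With $d=\mu_{s'}-\mu_s$, the entry $s\to s'$ has volume $q^{\lceil d/2\rceil-1}$ in $\phi$ and $q^{\lfloor d/2\rfloor}$ in $U$. The coordinate $s$ of $v$ has volume $q^{\lfloor\mu_s/2\rfloor}$. The total ratio of volumes is therefore $q$ raised to the power $\mathrm v(m)+\lfloor n^2/4\rfloor-\binom{n+1}2$.

It remains to average $\eta(\det\Delta)$ against the character. The entries of $\Delta$ of degree $\ge-n$ are free, vertical links give entries $1$, and the other entries vanish. The character involves exactly the horizontal links. The column $v$ behaves as a source of degree $n+1$, linked vertically to the corner if $m_{00}=0$. Rescaling a connected component of links, other than that of $v$, by a nonsquare shows that the average vanishes unless the component has even size. Since no box is linked to two boxes, $m$ must be admissible.

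Order the links by the degrees of their sources. Then $\Delta$ is triangular, with diagonal entry $1$ at vertical links and free at horizontal ones. The average is $(\kappa/\sqrt q)^H$, times $\eta_x$ of the sign of the permutation listing each source before its target, times a trivial sign. A flip changes the sign of this permutation and changes $H$ by two, while $\kappa^2=\eta_x(-1)$. Finally $H\equiv n(\la')\bmod2$.
\end{proof}

\subsection{Proof of the main theorem}
Multiplication by a trace zero element of $F'$ makes Higgs fields self-adjoint. After trivializing $L$ generically, their integrality condition is $\phi\La\subset\beta_x\La$ at unramified places and $\phi\La\subset\beta_x\pi\La$ at branch points, for an idele $\beta$ of degree $\ell+\rho/2$. We have $\eta(\beta)=\eps$, after adjusting a unit at a branch point if $\rho>0$.

Let $\xi$ be a square idele of large degree $c$, supported at $o$, and work modulo a fixed power of $T$. Consider the $p$-adic sum
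\[\Theta_n=\sum_E\frac{\#\{\phi\}\cdot\#\Hom(\nu^*E_\xi,E)}{\#\op{Aut}E}\]
over Hermitian bundles of rank $n$. Finitely many Hermitian spaces occur as generic fibres, and in each the self-dual adelic lattices form one orbit \cite{Ja}. So $\Theta_n$ is a finite sum of values of $J$ on unitary models.

\smallskip\emph{Step 1: comparison.}
In the linear model let $f=\prod_xf_x(\beta_x^{-1}\phi,v,w)$. Here $f_x=\mathbf 1$ at unramified places. At branch points, $f_x$ is the test function of $\omega_1$ times the indicator of $w\in\La_0^*$. The function $f$ is ample, since $\ell-\rho/2>2g-2$. We claim that
\begin{equation}\label{compare}
\Theta_n=\eps^{\binom n2}J(f_\xi).
\end{equation}
After Poisson summation in $\phi$, only nilpotent $y$ contribute to either side. On the unitary side this holds because $\deg\nu^*L>\deg\omega_{X'}$. So we may multiply the Fourier transform at $o$ by the indicator that the characteristic polynomial of $y$ is very close to the nilpotent one.

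Now insert the factor $\varphi(Q_Z)$ at every branch point, on both sides. By discreteness, a sufficiently sharp cutoff at $o$ still allows only nilpotent $y$. By Lemma \ref{springer}, neither side changes.

A regular rational orbit in the linear model has trivial stabilizer. It corresponds to one orbit in the Hermitian space with Gram matrix $(w\phi^{i+j}v)$. The contributions of these two orbits are products of local lattice counts, and their factors at $o$ agree for every $f_o$. The other factors agree by Lemmas \ref{FL} and \ref{match}, up to signs. Rescaling $\phi$ by $\beta$ gives the sign $\eps^{\binom n2}$. The signs $\eta_x(\op{disc})$ multiply to one whenever the counts are nonzero, since $\op{disc}$ is then a norm at all unramified places. Theorem \ref{transfer} gives \eqref{compare}.

\smallskip\emph{Step 2: the linear side.}
By Theorem \ref{linear}, we must compute $(P*P^\vee)(f_\xi)$ at $t=1$. Both $P$ and $P^\vee$ are equivariant. At a branch point we may therefore compute the constant term by summing over split lattices $\La_1\oplus\La_2$, of ranks $r$ and $s$.

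The matrix $\Delta$ is block triangular. If its first diagonal block is not injective, then $\det\Delta=0$. If that block is injective but not surjective, a row operation with nonsquare determinant shows that $\eta(\det\Delta)$ averages to zero. So $\La_2$ has equally many even and odd basis vectors. Up to a trivial sign, the weight is then $\omega_1(\La_1;\phi_1,v)\,\omega_0(\La_2^*;{}^t\phi_2,w)$. The local ratio of volumes is $(\#\mathbf k)^{-rs/2}$. Together with $|\beta|^{rs}$, these ratios give $q^{\ell rs}$.

Insert Proposition \ref{hook} and Lemmas \ref{ram} and \ref{domino} in \eqref{euler}. The product $\eta(\mathfrak d)\prod_x\kappa_x$ is the root number of $Z_{X'}/Z_X$, which is one. Also $\frac12\binom{n+1}2-\lfloor n^2/4\rfloor=\frac12\lceil n/2\rceil$. Hence the sum over $n$ of $q^{-\ell\binom n2}T^nP$, for the weights $\omega_\iota$, is exactly $\cH_\iota$. The normalization by $\La_0$ is an overall power of $t$ in each total rank. We obtain
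\begin{equation}\label{one}
\sum_n(\eps q^{-\ell})^{\binom n2}\Theta_nT^n=\cH_1(t^cT,t)\,\cH_0(t^{-c}T,t^{-1})\big|_{t=1}.
\end{equation}

\smallskip\emph{Step 3: the unitary side.}
Let $A'_0(T)$ and $B'(T,t)$ be the series $A_0$ and $B_+$ for $\nu^*L$-twisted Higgs bundles on $X'$, framed by $\nu^*E_\xi$, with the weights $q^{-2\ell\binom r2}T^r$. By \eqref{euler}, the corresponding series $P$ is $\cH'(t^{2c}T,t)$. Theorem \ref{linear} and duality give
\begin{equation}\label{two}
B'(T,1)^2A_0'(T)=\cH'(t^{2c}T,t)\,\cH'(t^{-2c}T,t^{-1})\big|_{t=1}.
\end{equation}

The positive part $I$ of the Harder--Narasimhan filtration of a unitary Higgs bundle is isotropic and contains the framing, and $I^\perp/I$ is semistable. Let these have ranks $r$ and $n_0$. With $I$ and $I^\perp/I$ fixed, the extensions are governed in two steps by complexes $\mathcal N\to\mathcal N\otimes L$ on $X$, where $\mathcal N$ has rank $2rn_0$ and $r^2$. These are direct summands of $\Hom$ complexes of Higgs bundles on $X'$, so their $H^2$ vanishes by Serre duality and slopes. By Riemann--Roch, the weighted number of extensions is $q^{\ell(2rn_0+r^2)}$.

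Write $\mathcal U(T)$ for the left side of Theorem \ref{main}. Since $\binom{n_0+2r}2=\binom{n_0}2+2rn_0+2r^2-r$, Lemma \ref{padic} shows that \eqref{one} equals $\mathcal U(T)B'(\eps T^2,1)$. Put
\[\sum_rG_{\iota,r}(t)T^r=\log\cH_\iota(T,t)-\tfrac12\log\cH'(\eps T^2,t).\]
By \eqref{two}, for infinitely many $c$ the function $t^{cr}G_{1,r}(t)+t^{-cr}G_{0,r}(t^{-1})$ is regular at $t=1$. Its value there is the coefficient of $T^r$ in $\log\mathcal U(T)-\frac12\log A_0'(\eps T^2)$. Its Laurent coefficients at $t=1$ are polynomials in $c$, so both statements hold for all $c$. Differentiating at $c=0$ shows that $G_{1,r}(t)-G_{0,r}(t^{-1})$ is regular too. Hence each $G_{\iota,r}$ is regular at $t=1$, and
\[\mathcal U(T)=A_0'(\eps T^2)^{1/2}\cdot\frac{\cH_0(T,t)\,\cH_1(T,t)}{\cH'(\eps T^2,t)}\bigg|_{t=1}.\]
Formula \eqref{res} for $X'$ completes the proof.\qed

\subsection{Alternative formulation}\label{alt}
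Let $X$ be geometrically connected, $X'=X\otimes\F_{q^2}$ and $e=\ell-2g+2>0$. Let $\mathbf H_r^{(k)}(t)$ be the Laurent polynomial $\mathbf H_r^\circ$ of \cite[Theorem 4.6]{MO} for the curve $X$ over $\F_{q^k}$. By definition,
\[
\log\sum_\la T^{|\la|}\prod_{s\in\la}(-q^at^{a-l})^e\,t^{(1-g)(2l+1)}Z_X(q^at^h)
=\sum_{k,r\ge1}\frac{\mathbf H_r^{(k)}(t^k)}{(1-t^k)(1-q^kt^k)}\frac{T^{kr}}k.
\]

\begin{corollary}
With $\delta(n)=(g-1)n^2+e\binom{n+1}2$, we have
\[\sum_{n\ge0}(-q)^{-\delta(n)}\#\fU_n(\F_q)\,T^n=\exp\sum_{k,r\ge1}\frac{\mathbf H_r^{(k)}((-1)^k)}{q^k-(-1)^k}\frac{T^{kr}}k.\]
\end{corollary}
\begin{proof}
Here $\eps=(-1)^e$ and $Z_h(t)=Z_X((-1)^ht)$. Replace $T$ by $\eps q^{g-1-\ell}(-t)^{1-g}T$. Then $\log\cH_0=\log\cH_1$ becomes the series above evaluated at $-t$, and $\log\cH'(\eps T^2,t)$ becomes twice the sum of its terms with even $k$. The quotient in Theorem \ref{main} yields the terms with odd $k$, and the residues yield those with even $k$.
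\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} P. Achar, A. Henderson, \emph{Orbit closures in the enhanced nilpotent cone}, Adv. Math. 219 (2008).
\bibitem{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).
\bibitem{BP} R. Beuzart-Plessis, \emph{A new proof of Jacquet--Rallis's fundamental lemma}, arXiv:1901.02653.
\bibitem{CL} C. Carr\'e, B. Leclerc, \emph{Splitting the square of a Schur function into its symmetric and antisymmetric parts}, J. Algebraic Combin. 4 (1995).
\bibitem{Ch} P.-H. Chaudouard, \emph{Comptage de fibr\'es de Hitchin pour le groupe $\mathrm{SL}(n)$}, arXiv:2505.11681.
\bibitem{CZ} P.-H. Chaudouard, M. Zydor, \emph{Le transfert singulier pour la formule des traces de Jacquet--Rallis}, arXiv:1611.09656.
\bibitem{CDP} W.-Y. Chuang, D.-E. Diaconescu, G. Pan, \emph{Wallcrossing and cohomology of the moduli space of Hitchin pairs}, Commun. Number Theory Phys. 5 (2011).
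\bibitem{Ga} E. Gansner, \emph{The Hillman--Grassl correspondence and the enumeration of reverse plane partitions}, J. Combin. Theory Ser. A 30 (1981).
\bibitem{Ja} R. Jacobowitz, \emph{Hermitian forms over local fields}, Amer. J. Math. 84 (1962).
\bibitem{LN} G. Laumon, B. C. Ng\^o, \emph{Le lemme fondamental pour les groupes unitaires}, Ann. of Math. 168 (2008).
\bibitem{Le} E. Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859, Springer, 2005.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.
\bibitem{Me} A. Mellit, \emph{Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures)}, Invent. Math. 221 (2020).
\bibitem{Mo} S. Mozgovoy, \emph{Solutions of the motivic ADHM recursion formula}, arXiv:1104.5698.
\bibitem{MO} S. Mozgovoy, R. O'Gorman, \emph{Counting twisted Higgs bundles}, arXiv:1901.02439.
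\bibitem{MS} S. Mozgovoy, O. Schiffmann, \emph{Counting Higgs bundles and type A quiver bundles}, arXiv:1705.04849.
\bibitem{Sch} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).
\bibitem{Sh1} C. Shu, \emph{E-polynomials of generic $\GL_n\rtimes\langle\sigma\rangle$-character varieties: branched case}, arXiv:2202.06506.
\bibitem{Sh2} C. Shu, \emph{E-polynomials of generic $\GL_n\rtimes\langle\sigma\rangle$-character varieties: unbranched case}, arXiv:2203.00856.
\bibitem{SW} D. Stanton, D. White, \emph{A Schensted algorithm for rim hook tableaux}, J. Combin. Theory Ser. A 40 (1985).
\bibitem{Th} W. Thurston, \emph{Conway's tiling groups}, Amer. Math. Monthly 97 (1990).
\bibitem{Yu} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, Duke Math. J. 156 (2011).
\bibitem{Zh} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).
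\end{thebibliography}
\end{document}
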